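# Global regularity for half-wave maps and the non-chiral intermediate Heisenberg ferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth solutions of the energy-critical half-wave maps equation, on the line or the circle, never blow up. No smallness, rationality or decay is assumed. The same holds for the non-chiral intermediate Heisenberg ferromagnet equation, including its periodic version, for which we also give a Lax pair and a solution formula. Both equations are globally well-posed in $H^s$ for every $s\ge1$. For half-wave maps this is sharp: the equation is known to be well-posed in $H^{1/2}$, but we show that it is ill-posed for $\frac12<s<1$. Finally, for generic smooth half-wave maps, every Sobolev norm above $H^{1/2}$ grows faster than any polynomial along a sequence of times.

## 1. Introduction

### 1.1 The equations

Let $0<\delta\le\infty$, let $\Omega=\{z=x+iy:0<y<\delta\}$, and let $\Gamma=\partial\Omega$, which consists of one or two lines. For a bounded function $u$ on $\Gamma$, let $\tilde u$ be its bounded harmonic extension, and put $\Lambda u=-\partial_y\tilde u|_\Gamma$. We study

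$$u_t=u\times\Lambda u,\qquad u(t,\cdot):\Gamma\to\mathbb S^2. \tag{1}$$

For $\delta=\infty$ we have $\Lambda=|D|$, and (1) is the **half-wave maps equation** [ZS, LS].

For $\delta<\infty$, the map $u$ is a pair $(u^0,u^1)$ and $\Lambda$ is the Fourier multiplier
$$\frac{k}{\sinh k\delta}\begin{pmatrix}\cosh k\delta&-1\\1&-\cosh k\delta\end{pmatrix}.$$
Up to time reversal, (1) is then the **non-chiral intermediate Heisenberg ferromagnet (ncIHF) equation** [BKL]. The periodic ncIHF equation of [BK] omits the zero mode of $\Lambda$. That mode contributes $u\times\mathbf c$, where $\mathbf c=\delta^{-1}\operatorname{mean}(u^0-u^1)$ is conserved. The two periodic versions therefore differ only by a uniform rotation about $\mathbf c$.

In all cases

$$\Lambda=\pm|D|+\Lambda_0, \tag{2}$$

with the plus sign on the lower line. Here $\Lambda_0$ is convolution with a smooth matrix kernel that is integrable together with all its derivatives.

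We write $C_b^\infty$ for the smooth functions with all derivatives bounded. Fix $\mathbf p\in\mathbb S^2$. The space $\mathcal X^s$ of maps $u:\Gamma\to\mathbb S^2$ has two meanings, and every statement holds for both:

- *on the line*, $u-\mathbf p\in H^s(\Gamma)$;
- *on the circle*, $u\in H^s_{\rm loc}$ has a fixed period, and norms are taken over one period.

We put $\mathcal X^\infty=\bigcap_s\mathcal X^s$.

### 1.2 Previous results

For half-wave maps, Gérard and Lenzmann found a Lax pair [GL1]. They proved local well-posedness in $H^s$ for $s>\frac32$ and global existence for rational data [GL2, GL3]. The flow on rational data extends to a continuous global flow $\Phi_t$ on $\mathcal X^{1/2}$. This was proved on the circle in [GL3], and on the line by Tang and Tian [TT]; a result on the line is also announced in [GL3]. Tang and Tian further proved ill-posedness for $s<\frac12$, and constructed special smooth non-rational global solutions by repeatedly perturbing rational ones.

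These results do not exclude blow-up of smooth solutions, even near a constant map. The known conservation laws control no Sobolev norm above $H^{1/2}$, and the dispersive methods of higher dimensions [KS] are unavailable. An explicit formula does not by itself prevent blow-up, as the Calogero–Sutherland derivative NLS shows [CL]. In [GL3, §2], Gérard and Lenzmann ask how the $H^s$ norms of non-rational solutions behave. They also pose the problem of proving or disproving global well-posedness in $H^s$ for $s>\frac12$.

For the ncIHF equation on the line, [BKL] gives a Lax pair and multi-solitons. In the periodic case, [BK] constructs solutions from elliptic spin Calogero–Moser dynamics, valid while the poles stay distinct and inside a strip, and leaves the existence of a Lax pair open. I know of no earlier result on the general Cauchy problem for this equation.

### 1.3 Results

**Theorem 1 (global regularity).** *Let $0<\delta\le\infty$. For every $u_0\in C_b^\infty(\Gamma;\mathbb S^2)$, equation (1) has a unique global solution with $u(0)=u_0$ that lies in $C_b^\infty([-\tau,\tau]\times\Gamma)$ for every $\tau$. The flow preserves $\mathcal X^\infty$.*

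**Theorem 2 (the Sobolev threshold is $s=1$).**

*(a) Let $0<\delta\le\infty$ and $s\ge1$. Every $u_0\in\mathcal X^s$ gives a unique solution $u\in C(\mathbb R;\mathcal X^s)$. The map $u_0\mapsto u$ is continuous from $\mathcal X^s$ to $C([-\tau,\tau];\mathcal X^s)$ for every $\tau$.*

*(b) Let $\delta=\infty$ and $\frac12<s<1$. For every $u_0\in\mathcal X^\infty$ and $t\neq0$ there are $u_{0,n}\in\mathcal X^\infty$ such that*
$$\|u_{0,n}-u_0\|_{H^s}\to0,\qquad \|u_n(t)-\mathbf p\|_{H^r}\to\infty\quad\text{for all }r>\tfrac12 .$$
*Moreover, for $u_0$ in a dense $G_\delta$ subset of $\mathcal X^s$, we have $\Phi_t(u_0)\notin\mathcal X^r$ for all $r>\frac12$ and all rational $t\ne0$.*

Thus, among $s\ge\frac12$, the half-wave maps equation is globally well-posed in $H^s$ exactly when $s=\frac12$ or $s\ge1$.

**Theorem 3 (generic weak turbulence).** *Let $\delta=\infty$. For $u_0$ in a dense $G_\delta$ subset of $\mathcal X^\infty$,*
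$$\limsup_{t\to+\infty}\,t^{-N}\|u(t)-\mathbf p\|_{H^r}=\infty\qquad\text{for all }r>\tfrac12\text{ and all }N.$$

Theorem 1 covers periodic, quasi-periodic and step-like data. It applies to the data of the numerical breather in [BK], so the apparent points of non-differentiability reported there are not singularities of the solution. Theorem 1 and the Lax pair of Section 2 also apply to the reduction $u^1=-u^0$. This is the intermediate Heisenberg ferromagnet equation $u_t=u\times D\coth(\delta D/2)u$, whose integrability was left open in [BKL]. Theorems 2(b) and 3 are proved only for $\delta=\infty$.

### 1.4 Method

We map $\Omega$ conformally to the disc. The shift operator, conjugated by the Lax propagator, solves an operator Riccati equation that can be integrated exactly. This follows the explicit-formula method of [GG1, Ge, GL2], and it is new for $\delta<\infty$.

Regularity then reduces to an estimate for solutions of $S^*f=\psi(T)f$ that is uniform as $|\psi|\to1$. Here $S$ is the shift and $T$ is the Toeplitz operator of the initial datum. We prove the estimate by a compactness argument, as in the classical limiting absorption principle [Ag]. Its first step is an approximate version of the commutator argument by which [GL2, GL3] exclude boundary eigenvalues. The Baire argument for Theorem 3 follows [Ha, GG2].

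Besides textbook facts, we use Calderón's commutator estimate [Ca], valid on the line and the circle:

$$\|[a,|D|]g\|_{L^r}\lesssim\|a_x\|_{L^p}\|g\|_{L^q},\qquad \tfrac1r=\tfrac1p+\tfrac1q,\quad 1<q,r<\infty,\quad 1<p\le\infty. \tag{3}$$

The flow $\Phi_t$ of [GL3, TT] is used only in the last sentence of Theorem 2(b). Since $-u(-t)$ solves (1) whenever $u$ does, we consider only $t\ge0$. An unmarked norm is an $L^2$ norm.

## 2. A Lax pair and a solution formula

Let $u\in C_b^\infty([0,t_1]\times\Gamma)$ solve (1). Put $U=u\cdot\sigma$, where $\sigma$ is the vector of Pauli matrices. Then
$$U=U^*,\qquad U^2=1,\qquad U_t=\tfrac i2[\Lambda U,U].$$
Operators act on $L^2(\Gamma;\mathbb C^2)$, even when $u$ is periodic. We write $\partial=\partial_x$.

Let $\phi$ be the following conformal map from $\Omega$ onto the unit disc, where $\kappa=\pi/(2\delta)$.

| | $\phi(z)$ | $a$ | $b$ | $\alpha(h)$ | $\beta(h)$ |
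|---|---|---|---|---|---|
| $\delta=\infty$ | $\frac{z-i}{z+i}$ | $-\frac i2$ | $\frac12$ | $1+\frac{ih}2$ | $-\frac{ih}2$ |
| $\delta<\infty$ | $\tanh\kappa(z-\frac{i\delta}2)$ | $\kappa$ | $0$ | $\cosh\kappa h$ | $\sinh\kappa h$ |

In both cases $\phi'=a+2ib\phi-\bar a\phi^2$. For real $h$ we have $|\alpha|^2-|\beta|^2=1$ and

$$\begin{pmatrix}\alpha&\beta\\ \bar\beta&\bar\alpha\end{pmatrix}=\exp h\begin{pmatrix}ib&a\\ \bar a&-ib\end{pmatrix},\qquad \phi(z+h)=\frac{\alpha\phi(z)+\beta}{\bar\beta\phi(z)+\bar\alpha}. \tag{4}$$

Let $e=\sqrt{\phi'/2\pi}$. The map $g\mapsto(g\circ\phi)e$ is unitary from $L^2$ of the unit circle, with normalized measure, onto $L^2(\Gamma)$. We identify the two spaces and write $\zeta=\phi$ for the variable on the circle.

Let $\mathcal H_+$ be the Hardy space, $\mathcal H_-$ its orthogonal complement, and $\Pi_\pm$ the projections. By (4), translations preserve $\mathcal H_+$, so $\Pi_\pm$ commute with $\partial$. On $\mathcal H_+$ define
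$$Sg=\zeta g,\qquad Tg=\Pi_+(Ug),\qquad Hg=\Pi_-(Ug).$$
A subscript $0$ on $U$, $T$ or $H$ refers to time zero. For $g\in\mathcal H_+$, the vector $g(0)\in\mathbb C^2$ is the value at the centre of the disc.

**Lemma 1 (Lax pair).** *There are unitary operators $W(t)$, commuting with $\Pi_\pm$, such that $U(t)=W(t)U_0W(t)^*$.*

*Proof.* Put $J=\Pi_+-\Pi_-$ and
$$M=\tfrac12(JU+UJ)=\Pi_+U\Pi_+-\Pi_-U\Pi_-,\qquad B=-\partial M+\tfrac12U_xJ+\tfrac i2(\Lambda U).$$
Since $[\partial,M]=\frac12(JU_x+U_xJ)$, the operator $B$ is skew-symmetric. On $\mathcal H_+$ it equals

$$B=-\partial T+\partial_z\tilde U, \tag{5}$$

because $\frac12(U_x+i\Lambda U)$ is the boundary value of the bounded holomorphic function $\partial_z\tilde U$. So $B$ preserves $\mathcal H_+$, and by skew-symmetry it preserves $\mathcal H_-$.

From $U^2=1$ we get $MU=UM$ and $UU_x=-U_xU$. Hence $[\partial M,U]=U_xM$ and $[U_xJ,U]=2U_xM$. Therefore
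$$[B,U]=\tfrac i2[\Lambda U,U]=U_t.$$

The operator $B$ maps $H^{k+1}(\Gamma)$ to $H^k(\Gamma)$, and $[\partial^k,B]$ maps $H^k(\Gamma)$ to $L^2(\Gamma)$, continuously in $t$. The usual Friedrichs mollifier argument therefore solves $\dot W=BW$, $W(0)=1$. The solution is unitary, preserves every $H^k(\Gamma)$, and commutes with $\Pi_\pm$. Finally, $\frac d{dt}(W^*UW)=0$. ∎

**Lemma 2 (solution formula).** *The isometry $\Sigma(t)=W(t)^*SW(t)$ of $\mathcal H_+$ satisfies*

$$\Sigma(t)\big(\bar\beta(tT_0)S+\bar\alpha(tT_0)\big)=\alpha(tT_0)S+\beta(tT_0). \tag{6}$$

*Proof.* By (5), $[S,B]=\partial[T,S]+\phi'T$ on $\mathcal H_+\cap H^1(\Gamma)$. Since $S^*TS=T$, the range of $[T,S]$ lies in $\ker S^*=e\,\mathbb C^2$. On this space $\partial$ acts as $ib-\bar aS$, because $e'/e=\phi''/2\phi'$. Hence
$$[S,B]=(ib-\bar aS)(TS-ST)+(a+2ibS-\bar aS^2)T=aT+ib(TS+ST)-\bar aSTS.$$
As $W^*TW=T_0$, we obtain
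$$\dot\Sigma=aT_0+ib(T_0\Sigma+\Sigma T_0)-\bar a\,\Sigma T_0\Sigma .$$
Write (6) as $\Sigma Z_2=Z_1$. By (4),
$$\dot Z_1=T_0(ibZ_1+aZ_2),\qquad \dot Z_2=T_0(\bar aZ_1-ibZ_2).$$
So $Z=\Sigma Z_2-Z_1$ solves $\dot Z=(ibT_0-\bar a\Sigma T_0)Z$ with $Z(0)=0$. Thus $Z=0$. ∎

*Remark (not used below).* For the ncIHF equation, (6) determines the solution as follows. The bracket in (6) is invertible, so $\Sigma(t)$ is explicit. Let $E(t):\mathbb C^2\to\mathcal H_+$ be the restriction of $W(t)^*$ to the constants on the disc, so that $EE^*=1-\Sigma\Sigma^*$. Since $b=0$, (5) gives $(B\xi)(0)=0$ for constant $\xi$, that is, $E^*\dot E=0$. Hence $E$ solves the linear equation $\dot E=-\big(\frac d{dt}\Sigma\Sigma^*\big)E$. For $n\ge0$, the $n$-th Fourier coefficient of $U(t)$ in the variable $\zeta$ is $E^*\Sigma^{*n}T_0E$.

## 3. The boundary estimate

In this section $U$ is any measurable matrix function on the unit circle with $U=U^*$ and $U^2=1$. Put $T_-=\Pi_-U\Pi_-$. From $U^2=1$ we get $1-T^2=H^*H$ and $TH^*=-H^*T_-$. Hence, for continuous $r$,

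$$r(T)(1-T^2)=H^*r(-T_-)H. \tag{7}$$

For $g\in\mathcal H_+$ we also have

$$S^*g=\bar\zeta\,(g-g(0)),\qquad [S^*,T]g=\Theta\, g(0),\qquad\text{where }\ \Theta\xi=H^*(\bar\zeta\xi). \tag{8}$$

Fix smooth cutoffs $\chi_0,\chi_1$ on the circle, with values in $[0,1]$ and with $\chi_1=1$ near $\operatorname{supp}\chi_0$. Fix a precompact set $\mathcal V$ in $H^1$ of the circle, and assume that
$$V:=\chi_1U\in\mathcal V.$$
Implicit constants may depend on $\chi_0,\chi_1,\mathcal V$. Define
$$\|g\|_A=\sum_k|\hat g(k)|,\qquad\|g\|_P=\sup_k|\hat g(k)|,\qquad \|g\|_Y=\|\chi_0g\|_P+\|(1-\chi_0)g\|.$$
Then $\|g\|_P\le\|g\|_Y\le2\|g\|$ and $\|hg\|_P\le\|h\|_A\|g\|_P$.

**Lemma 3.** *Let $f\in\mathcal H_+$ and $g\in\mathcal H_-$.*

*(a) $\|Hf\|\lesssim\|f\|_Y$ and $\|\chi_0H^*g\|_A\lesssim\|g\|$.*

*(b) $\|m(T)f\|_Y\lesssim\|m\|_{C^2[-1,1]}\|f\|_Y$.*

*(c) $|\langle Hf,g\rangle|\lesssim(1+\|V\|_{H^2})\|f\|_Y\|g\|_Y$.*

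*(d) Let $U_n$ be symbols as above, with Hankel operators $H_n$. Let $f_n\in\mathcal H_+$ satisfy $\|f_n\|_Y\le1$, $\|(1-\chi_0)f_n\|\to0$, and $\hat f_n(k)\to0$ for each $k$. Then $\|H_nf_n\|\to0$.*

*Proof.* The commutator $[\Pi_-,U]$ equals $H$ on $\mathcal H_+$ and $-H^*$ on $\mathcal H_-$. It is the sum of the skew-adjoint operators
$$Q_1=[\Pi_-,V],\qquad Q_2=[\Pi_-,(1-\chi_1)U].$$
The $(j,k)$ matrix entry of $Q_1$ is $\pm\hat V(j-k)$ if exactly one of $j,k$ is negative, and zero otherwise. So
$$|\widehat{Q_1h}(j)|\le\|h\|_P\sum_{|n|\ge\max(|j|,1)}|\hat V(n)|.$$
Hardy's inequality $\sum_{j\ge1}(\sum_{n\ge j}a_n)^2\le4\sum n^2a_n^2$ and duality give

$$\|Q_1h\|\lesssim\|V\|_{H^1}\|h\|_P,\qquad\|Q_1h\|_A\lesssim\|V\|_{H^1}\|h\|. \tag{9}$$

The operator $Q_2$ is bounded on $L^2$. Also $Q_2\chi_0=-U(1-\chi_1)\Pi_-\chi_0$ and $\chi_0Q_2=\chi_0\Pi_-(1-\chi_1)U$. The kernel of $\Pi_-$ is smooth off the diagonal, so

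$$\|Q_2\chi_0h\|\lesssim\|\chi_0h\|_{H^{-1}}\lesssim\|\chi_0h\|_P,\qquad\|\chi_0Q_2h\|_A\lesssim\|h\|. \tag{10}$$

This proves (a).

For (b), write $m(\lambda)=m_0+m_1\lambda+(1-\lambda^2)r(\lambda)$, where $|m_0|+|m_1|+\sup|r|\lesssim\|m\|_{C^2}$. Then
$$m(T)f=m_0f+m_1Uf-m_1Hf+r(T)H^*Hf.$$
We have $\|Uf\|_Y\lesssim\|f\|_Y$, because $\chi_0Uf=V\chi_0f$ and $\|V\|_A\lesssim1$. By (a), the last two terms have $L^2$ norm $\lesssim\|m\|_{C^2}\|f\|_Y$.

For (c), the coefficient $\hat V(n)$ occurs $|n|$ times in the matrix of $Q_1$, and $\sum|n||\hat V(n)|\lesssim\|V\|_{H^2}$. This bounds $\langle Q_1f,g\rangle$. Since $\chi_0Q_2\chi_0=0$,
$$\langle Q_2f,g\rangle=\langle Q_2f,(1-\chi_0)g\rangle-\langle(1-\chi_0)f,Q_2\chi_0g\rangle,$$
and (10) applies.

For (d), we have $\chi_0f_n\to0$ in $H^{-1}$, so the $Q_2$ part tends to zero by (10). In the $Q_1$ part, truncate $V_n$ at frequency $N$. By (9) and the precompactness of $\mathcal V$, the error is small uniformly in $n$ when $N$ is large. The truncated commutator involves only the coefficients $\hat f_n(k)$ with $|k|\le N$, and these tend to zero. ∎

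The next proposition is the central estimate. Its constant does not deteriorate as $|\psi|$ approaches $1$.

**Proposition 4.** *Fix also a convex open neighbourhood $\mathcal O\subset\mathbb C$ of $[-1,1]$ and a number $R$. Let $\psi$ be holomorphic on $\mathcal O$, with*
$$|\psi|<1\ \text{ on }[-1,1],\qquad|\psi|\le R\ \text{ on }\mathcal O,\qquad|\bar\zeta-\psi(\lambda)|\ge R^{-1}\ \text{ for }\lambda\in\mathcal O,\ \zeta\in\operatorname{supp}(1-\chi_0).$$
*Then every $f\in\mathcal H_+$ with $S^*f=\psi(T)f$ satisfies*
$$\|f\|_Y\le C|f(0)|,$$
*where $C$ depends only on $\chi_0,\chi_1,\mathcal V,\mathcal O,R$.*

*Proof.* Otherwise there is a sequence of such triples $(U,\psi,f)$ with $\|f\|_Y=1$ and $f(0)\to0$. We omit the index. All limits are taken along this sequence.

*Step 1. For every $k\ge0$, $\xi_k:=(T^kf)(0)\to0$.*

Since $|g(0)|^2=\|g\|^2-\|S^*g\|^2$, we have $|\xi_0|^2=\langle(1-|\psi|^2)(T)f,f\rangle$. As $\|T\|\le1$, the spectral theorem gives
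$$\|T^kf\|^2-\|\psi(T)T^kf\|^2\le|\xi_0|^2.$$
By (8),
$$S^*T^kf=\psi(T)T^kf+\sum_{j<k}T^{k-1-j}\Theta\xi_j.$$
Expand the square of the norm and discard a nonnegative term. This gives
$$|\xi_k|^2=\|T^kf\|^2-\|S^*T^kf\|^2\le|\xi_0|^2+2\sum_{j<k}\big|\langle HT^{2k-1-j}\psi(T)f,\bar\zeta\xi_j\rangle\big|.$$
By Lemma 3(a) and (b), the last sum is at most $C_k\sum_{j<k}|\xi_j|$. The claim follows by induction.

*Step 2. With $R_\lambda=(\lambda-T)^{-1}$, the function $\varrho(\lambda)=(R_\lambda f)(0)$ tends to zero locally uniformly off $[-1,1]$.*

By Lemma 3(b), the functions $\varrho$ are holomorphic and locally uniformly bounded on the connected set $(\mathbb C\cup\{\infty\})\setminus[-1,1]$. At infinity, $\varrho(\lambda)=\sum_k\xi_k\lambda^{-k-1}$. Step 1 and Montel's theorem give the claim.

*Step 3. $\|(1-\chi_0)f\|\to0$ and $\|Hf\|\to0$.*

Since $[S^*,R_\lambda]=R_\lambda[S^*,T]R_\lambda$, we have

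$$(S^*-\psi(T))R_\lambda f=R_\lambda\Theta\varrho(\lambda). \tag{11}$$

Fix a contour in $\mathcal O$ winding once around $[-1,1]$. On it, the right side of (11) tends to zero uniformly in $L^2$. Multiply (11) by $\psi(\lambda)^k$ and integrate. We get $S^*\psi(T)^kf-\psi(T)^{k+1}f\to0$ in $L^2$. By induction, $S^{*k}f-\psi(T)^kf\to0$ in $L^2$. Therefore
$$\hat f(k)=(S^{*k}f)(0)=\frac1{2\pi i}\oint\psi(\lambda)^k\varrho(\lambda)\,d\lambda+o(1)\to0.$$

Next, use (8) to rewrite (11) as
$$(\bar\zeta-\psi(\lambda))R_\lambda f=(\bar\zeta+R_\lambda\Theta)\varrho(\lambda)+(\psi(T)-\psi(\lambda))R_\lambda f.$$
The last term extends holomorphically to all of $\mathcal O$. Multiply by $(1-\chi_0)/(\bar\zeta-\psi(\lambda))$, which is bounded and holomorphic in $\lambda\in\mathcal O$, and integrate:
$$(1-\chi_0)f=\frac1{2\pi i}\oint\frac{1-\chi_0}{\bar\zeta-\psi(\lambda)}\,(\bar\zeta+R_\lambda\Theta)\varrho(\lambda)\,d\lambda.$$
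This tends to zero in $L^2$. Lemma 3(d) now gives $\|Hf\|\to0$.

*Step 4. $\|\chi_0f\|_P\to0$.*

Write $f=f_++f_-$ with $f_\pm=\frac12(1\pm T)f$. Define $r_\pm$ by
$$\tfrac12(1\pm\lambda)\big(\psi(\lambda)-\psi(\pm1)\big)=(1-\lambda^2)\,r_\pm(\lambda).$$
These functions are uniformly bounded on $[-1,1]$. By (7) and (8),
$$(\bar\zeta-\psi(\pm1))f_\pm=h_\pm,\qquad h_\pm=\bar\zeta f_\pm(0)\pm\tfrac12\Theta f(0)+H^*r_\pm(-T_-)Hf.$$
Lemma 3(a) gives
$$\|\chi_0h_\pm\|_A\lesssim|\xi_0|+|\xi_1|+\|Hf\|\to0.$$
The function $(\bar\zeta-\psi(\pm1))^{-1}=\sum_{k\ge0}\psi(\pm1)^k\zeta^{k+1}$ has $P$-norm $1$. Hence $\|\chi_0f_\pm\|_P\le\|\chi_0h_\pm\|_A\to0$.

Steps 3 and 4 contradict $\|f\|_Y=1$. ∎

## 4. A priori bounds

Define the maximal energy density
$$\mathcal E(u)=\sup_{x\in\Gamma}\int_{\mathbb R}\frac{|u(x+h)-u(x)|^2}{h^2}\,dh.$$
Call a set of initial data *tight* if the translates of its elements form a precompact subset of $H^1_{\rm loc}(\Gamma)$. Bounded subsets of $C_b^2$ are tight, and so are precompact subsets of $\mathcal X^1$.

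**Proposition 5.** *Let $\mathcal F$ be tight and let $\tau>0$. There is a constant $C$ such that every solution $u\in C_b^\infty([0,t_1]\times\Gamma)$ with $t_1\le\tau$ and $u_0\in\mathcal F$ satisfies*
$$\mathcal E(u(t))\le C,\qquad\|u_x(t)\|_\infty+\|\Lambda u(t)\|_\infty\le C\|u_0\|_{C_b^2}\qquad(0\le t\le t_1).$$

*Proof.* By translation invariance, it suffices to prove the bounds at the points of $\Gamma$ with real part zero. Choose $\chi_0,\chi_1\in C_c^\infty(\Gamma)$ as in Section 3, with $\chi_0=1$ for $|x|\le\tau+1$. Transport them to the circle by $\phi$. By tightness, all the functions $\chi_1U_0$ and $-\chi_1\bar U_0$ that occur lie in one precompact set $\mathcal V\subset H^1$.

Let $z\in\Omega$ have real part zero and distance at most $1$ from $\Gamma$. Put $\omega=\phi(z)$ and $k_\omega=(1-\bar\omega\zeta)^{-1}$. For a unit vector $\xi\in\mathbb C^2$, let
$$F=W(t)^*(k_\omega\xi).$$
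We claim that, uniformly in $z$, $t$ and $u_0$,

$$\|F\|_Y\lesssim1. \tag{12}$$

We have $\Sigma^*F=\bar\omega F$ and $\|F\|^2=(1-|\omega|^2)^{-1}$. The adjoint of (6) gives
$$S^*(\bar\alpha-\bar\omega\beta)(tT_0)F=(\bar\omega\alpha-\bar\beta)(tT_0)F.$$
Put $n(\lambda)=(\bar\alpha-\bar\omega\beta)(t\lambda)$ and $f=n(T_0)F$. Since $|n|\ge|\alpha|-|\beta|$, the function $1/n$ is uniformly bounded in $C^2[-1,1]$. By (4),
$$S^*f=\psi(T_0)f,\qquad\psi(\lambda)=\overline{\phi(z-t\bar\lambda)}.$$

The map $\phi$ is holomorphic near $\bar\Omega$. For $\lambda\in[-1,1]$, the points $\phi(z-t\lambda)$ lie in the open disc, and also in a fixed compact set disjoint from $\operatorname{supp}(1-\chi_0)$. So Proposition 4 applies with fixed $\mathcal O$ and $R$. Moreover $|\bar\alpha-\bar\omega\beta|^2-|\bar\omega\alpha-\bar\beta|^2=1-|\omega|^2$, so
$$|f(0)|^2=\|f\|^2-\|S^*f\|^2=(1-|\omega|^2)\|F\|^2=1.$$
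Thus $\|f\|_Y\lesssim1$. Lemma 3(b) with $m=1/n$ gives (12).

*The energy density.* By Lemmas 1 and 3(a),
$$\|H(t)k_\omega\xi\|=\|H_0F\|\lesssim1.$$
Let $U_-=\Pi_-U(t)$, extended antiholomorphically to the disc. Then $H(t)k_\omega\xi=(U_--U_-(\omega))k_\omega\xi$. The function $U(t)-\tilde U(t,\omega)$ is the sum of $U_--U_-(\omega)$ and its adjoint. Hence
$$\int_{|\zeta|=1}\frac{|U(t,\zeta)-\tilde U(t,\omega)|^2}{|\zeta-\omega|^2}\,|d\zeta|\lesssim1.$$
Let $z$ tend to $\Gamma$ and apply Fatou's lemma. This bounds the part $|h|\le1$ of the integral defining $\mathcal E$. The part $|h|>1$ is bounded because $|u|=1$.

*The gradient.* Let $\mathcal Cg=\bar\zeta\bar g$. This antiunitary involution exchanges $\mathcal H_+$ and $\mathcal H_-$ and preserves the $Y$-norm. On $L^2(\Gamma)$ it is complex conjugation followed by multiplication by $\bar\phi\phi'/|\phi'|$. That factor equals $\pm i$ on each line, so $\mathcal C$ commutes with $\partial$.

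The function $U'=-\bar U$ is also a solution, and its operator $B$ is $\mathcal CB\mathcal C$. Its propagator is therefore $W'=\mathcal CW\mathcal C$. For a unit vector $\xi'$, the function $F'=W'(t)^*(k_\omega\xi')$ satisfies (12). Expanding $\zeta k_\omega^2$ in powers of $\zeta$, we find
$$\xi'^{\top}\,\partial_{\bar\omega}\tilde U(t,\omega)\,\xi=\langle U(t)k_\omega\xi,\mathcal C(k_\omega\xi')\rangle=\langle H_0F,\mathcal CF'\rangle.$$
By Lemma 3(c), this is $O(\|u_0\|_{C_b^2})$. Since $\tilde U$ is Hermitian, the same bound holds for its full gradient. Letting $z$ tend to $\Gamma$ bounds $u_x$ and $\Lambda u$. ∎

## 5. Proof of Theorem 1

Let $\rho=(\eta(x-x_0)+i)^{-1}$, with $0<\eta\le1$ and $x_0\in\mathbb R$. The symbol of $\Lambda$ is Lipschitz, so $[\Lambda,x]$ is bounded on $L^2$. We have
$$\rho\Lambda w=\Lambda(\rho w)+\eta\rho\,[\Lambda,x](\rho w),$$
first for $w\in C_c^\infty$ and then, by truncation, for $w\in C_b^\infty$. In particular $\|\rho\Lambda w\|\lesssim\|\rho w\|+\|\rho w_x\|$.

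The matrix $u\times$ is skew-adjoint, so $2\operatorname{Re}\langle u\times|D|g,g\rangle=\langle[u\times,|D|]g,g\rangle$. By (2) and (3), a solution $w\in C_b^\infty$ of $w_t=u\times\Lambda w+G$ satisfies

$$\tfrac d{dt}\|\rho w\|\le C(1+\|u_x\|_\infty)\|\rho w\|+\|\rho G\|. \tag{13}$$

**Uniqueness.** The difference $w=u-v$ of two solutions has $G=w\times\Lambda v$. Gronwall's lemma applies.

**Higher derivatives.** For $w=\partial^ku$,

$$G=\sum_{j=1}^k\binom kj\,\partial^ju\times\Lambda\partial^{k-j}u. \tag{14}$$

Take $\eta=1$ and put $N_k=\sum_{j\le k}\sup_{x_0}\|\rho\,\partial^ju\|$. Let $K=1+\|u_x\|_\infty+\|\Lambda u\|_\infty$, which is bounded by Proposition 5.

The terms $j=1$ and $j=k$ in (14) contribute $O(KN_k)$ to $\|\rho G\|$. For $2\le j\le k-1$, Sobolev embedding gives $\|\Lambda\partial^{k-j}u\|_\infty\lesssim N_k$, so these terms contribute $O(N_{k-1}N_k)$. Induction on $k$ and Gronwall's lemma now bound every $N_k$. Hence, on any interval $[0,t_1]$ with $t_1\le\tau$, each $C_b^k$ norm of $u$ is bounded in terms of $\tau$ and finitely many $C_b^j$ norms of $u_0$.

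**Existence.** For smooth periodic data, the standard Friedrichs scheme for symmetric hyperbolic systems gives a local smooth solution [Ta, Ch. 16]; compare [GL2, App. D]. The required energy estimates are (13) and (14) over a period, with $\rho=1$. The solution stays on the sphere because $u\cdot u_t=0$. It continues while its derivatives remain bounded, so it is global.

For general $u_0\in C_b^\infty$, consider the data $u_0(n\sin(x/n))$ on each line. They are periodic, bounded in every $C_b^k$, and converge locally to $u_0$. Our bounds do not depend on the period. By the Arzelà–Ascoli theorem, a subsequence of the solutions converges locally with all derivatives. The kernel of $\Lambda$ is integrable at infinity, so the limit solves (1).

**Preservation of $\mathcal X^\infty$.** Periodicity is preserved by uniqueness. On the line, apply (13) to $u-\mathbf p$, for which $G=0$, and to $\partial^ku$, for which now $\|\rho G\|\lesssim\sum_{1\le j\le k}\|\rho\,\partial^ju\|$. The constants do not depend on $\eta$. Apply Gronwall's lemma and let $\eta\to0$. ∎

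## 6. Proof of Theorem 2(a)

Norms are now taken over the line or over one period. We first show that $\mathcal E$ can replace the Lipschitz norm in the energy estimates.

**Lemma 6.** *Two solutions $u,v\in C([0,\tau];\mathcal X^1)$ satisfy*

$$\tfrac d{dt}\|u-v\|^2\lesssim(1+\mathcal E(u)+\mathcal E(v))\|u-v\|^2. \tag{15}$$

*A solution with data in $\mathcal X^\infty$ satisfies, with $q=u_{xx}+|u_x|^2u$,*

$$\tfrac d{dt}\|u_x\|^2\lesssim(1+\mathcal E(u))\|u_x\|^2,\qquad\tfrac d{dt}\|q\|^2\lesssim(1+\mathcal E(u))\|u_x\|_{H^1}^2. \tag{16}$$

*Proof.* Any four points $a,a',c,c'\in\mathbb S^2$ satisfy

$$|\det(a-c,\,a'-c',\,a-a')|\le\tfrac12|a-c|\,|a'-c'|\,|a-a'|\,|c-c'|. \tag{17}$$

To see this, put $p_1=c-a$, $p_2=a'-a$ and $p_3=c'-a$. The left side is $|\det(p_1,p_2,p_3)|$, so we may assume that all $p_j\ne0$. The inverted points $\hat p_j=p_j/|p_j|^2$ lie in the plane $\hat p\cdot a=-\frac12$. Hence
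$$|\det(\hat p_1,\hat p_2,\hat p_3)|\le\tfrac12|\hat p_1-\hat p_3|\,|\hat p_2-\hat p_3|=\frac{|p_1-p_3|\,|p_2-p_3|}{2|p_1|\,|p_2|\,|p_3|^2},$$
which is (17). Letting $c\to a$ and $c'\to a'$ along tangent directions gives
$$|\det(w,w',a-a')|\le\tfrac12|w|\,|w'|\,|a-a'|^2\qquad(w\perp a,\ w'\perp a').$$

For real $w\in H^1$, the difference-quotient formula for $|D|$ gives, on each line,
$$\langle w,u\times|D|w\rangle=\frac1{2\pi}\iint\frac{\det\big(w(x),w(x+h),u(x)-u(x+h)\big)}{h^2}\,dh\,dx.$$
By the two determinant bounds and Schur's test,

$$|\langle w,u\times|D|w\rangle|\lesssim\begin{cases}(\mathcal E(u)+\mathcal E(v))\|w\|^2&\text{if }w=u-v,\\ \mathcal E(u)\|w\|^2&\text{if }w\perp u.\end{cases} \tag{18}$$

For $w=u-v$ and for $w=u_x$ we have $\frac12\frac d{dt}\|w\|^2=\langle w,u\times\Lambda w\rangle$. With (2), this proves (15) and the first part of (16).

For the second part, note that $q\perp u$ and $|q|\le|u_{xx}|$. We have
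$$\tfrac12\tfrac d{dt}\|q\|^2=\langle q,\,u_{xxt}+|u_x|^2u_t\rangle=\langle q,\,u\times\Lambda u_{xx}+2u_x\times\Lambda u_x\rangle.$$
The operator $\Lambda_0$ contributes $O(\|u_x\|_{H^1}^2)$, since $\|\Lambda_0u_x\|_\infty\lesssim1$. On each line, $|D|$ contributes, up to sign,
$$\langle q,u\times|D|q\rangle-\big\langle q,[u\times,|D|](|u_x|^2u)\big\rangle+2\langle q\times u_x,|D|u_x\rangle.$$
The first term is controlled by (18). In the third, $q\times u_x$ is parallel to $u$, and $u\cdot|D|u_x=[u\cdot,|D|]u_x$. By (3), the last two terms are therefore $O(\|q\|\,\|u_x\|_{L^6}^3)$.

Let $\mathsf M$ be the uncentred maximal function. Taylor's formula gives
$$|u_x(x)|\le h^{-1}|u(x+h)-u(x)|+h\,\mathsf Mu_{xx}(x).$$
Average over $0<h<r$ to get $|u_x|\le(\mathcal E(u)/r)^{1/2}+r\,\mathsf Mu_{xx}$. Optimizing in $r$, as in Hedberg's inequality, gives $|u_x|^3\lesssim\mathcal E(u)\,\mathsf Mu_{xx}$. Hence $\|u_x\|_{L^6}^3\lesssim\mathcal E(u)\|u_{xx}\|$, which completes the proof. ∎

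Hardy's inequality gives $\mathcal E(u)\lesssim1+\|u_x\|^2$. So (15) proves uniqueness in $C([0,\tau];\mathcal X^1)$.

Fix $s\ge1$. Let $k=2$ if $s<2$, and let $k>s$ be any integer otherwise. Let $\mathcal F\subset\mathcal X^\infty$ be precompact in $\mathcal X^1$, and also bounded in $\mathcal X^2$ if $s\ge2$. We claim that solutions with data in $\mathcal F$ satisfy, on $[0,\tau]$,

$$\|u(t)-v(t)\|\le C\|u_0-v_0\|,\qquad\|u(t)-\mathbf p\|_{H^k}\le C(1+\|u_0-\mathbf p\|_{H^k}). \tag{19}$$

By Proposition 5, $\mathcal E$ is uniformly bounded. Lemma 6 then gives the first estimate and a bound on $\|u-\mathbf p\|_{H^1}$. Next,
$$\|u_{xx}\|^2=\|q\|^2+\|u_x\|_{L^4}^4,\qquad \|u_x\|_{L^4}^4\lesssim\|u_x\|^3\|u_x\|_{H^1}.$$
So $\|u_x\|_{H^1}\le C(1+\|q\|)$, and (16) proves the case $k=2$. If $s\ge2$, that case bounds $K=1+\|u_x\|_\infty+\|\Lambda u\|_\infty$. By the Moser product estimate, the function $G$ in (14) satisfies $\|G\|\lesssim K\|u-\mathbf p\|_{H^k}$. Then (13) with $\rho=1$ proves (19).

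We finish with a Bona–Smith argument [BS]. Let $\mathcal K\subset\mathcal X^s$ be compact, and let $P_j$ be a smooth Fourier cutoff to frequencies $\lesssim2^j$. For $u_0\in\mathcal K$ and large $j$, put $u_{0,j}=P_ju_0/|P_ju_0|$. These data form a set $\mathcal F$ as above. Define
$$c_j=2^{sj}\|(1-P_j)u_0\|+2^{(s-k)j}\big(1+\|P_ju_0-\mathbf p\|_{H^k}\big).$$
Since $0<s<k$, we have $\sum_{j\ge j_0}c_j^2\to0$ as $j_0\to\infty$, uniformly on $\mathcal K$.

Let $u_j$ be the solution with datum $u_{0,j}$. By (19) and Moser's composition estimate,
$$2^{sj}\|u_{j+1}-u_j\|+2^{(s-k)j}\|u_{j+1}-u_j\|_{H^k}\lesssim c_j+c_{j+1}\qquad\text{on }[0,\tau].$$
So the part of $u_{j+1}-u_j$ at frequency $2^l$ has $H^s$ norm $\lesssim2^{-\theta|j-l|}(c_j+c_{j+1})$, where $\theta=\min(s,k-s)$. Young's inequality gives
$$\sup_{[0,\tau]}\|u_{j_1}-u_{j_0}\|_{H^s}^2\lesssim\sum_{j\ge j_0}c_j^2\qquad(j_1>j_0).$$
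Thus $u_j$ converges in $C([0,\tau];\mathcal X^s)$ to a solution, uniformly for $u_0\in\mathcal K$. Each map $u_0\mapsto u_j$ is continuous on $\mathcal K$, by (19) and interpolation. The limit is therefore continuous on every compact set, and hence continuous. ∎

## 7. Focusing: proofs of Theorems 2(b) and 3

Let $\delta=\infty$. In the periodic case, rescale so that the period is $2\pi$. Operators still act on $L^2(\mathbb R;\mathbb C^2)$, and $\mathcal H_+$ consists of the functions with nonnegative frequencies.

Let $f\in\mathcal H_+$ be a Schwartz function. Since $(S-1)(x+i)f=-2if$, applying (6) to $(x+i)f$ gives
$$SW(x+i+tT_0)f=W(x-i+tT_0)f.$$
As $1-S=2i/(x+i)$, this says that $xWf=W(x+tT_0)f$.

For any $x_*\in\mathbb R$, Lemma 1 gives
$$\|H_0f\|=\|H(t)Wf\|\le\|(U(t)-U(t,x_*))Wf\|.$$
For $0<\gamma<1$, the $H^{1/2+\gamma}$ norm controls the $C^\gamma$ seminorm. Hölder's inequality therefore yields

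$$\|H_0f\|\lesssim\|u(t)-\mathbf p\|_{H^{1/2+\gamma}}\,\|f\|^{1-\gamma}\,\|(x-x_*+tT_0)f\|^\gamma. \tag{20}$$

We now add a small rapid oscillation to the datum. Its local speed depends on its amplitude, and we choose the amplitude so that a whole interval reaches one point at time $t$.

**Lemma 7.** *Let $u_0\in\mathcal X^\infty$, $t>0$, $0<L\le1$ and $m\ge1$. Assume $\varepsilon:=(L/t)^{1/2}\le\frac12$. There is $u_0^\sharp\in\mathcal X^\infty$ such that, for all $s\ge0$, $0<\gamma<1$ and $N$,*

$$\|u_0^\sharp-u_0\|_{H^s}\lesssim\varepsilon L^{1/2}(m/L)^s, \tag{21}$$

$$\varepsilon\lesssim m^{-N}+\big((1+t)m^{-N}\big)^\gamma\,\|u^\sharp(t)-\mathbf p\|_{H^{1/2+\gamma}}. \tag{22}$$

*The constants do not depend on $t$, $L$ or $m$.*

*Proof.* Fix a real $\vartheta\in C_c^\infty(-1,1)$ with $|\vartheta|\le2$ and $\vartheta(y)^2=1+y$ for $|y|\le\frac12$. With $\vartheta$ evaluated at $x/L$, put
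$$\nu=1-\varepsilon^2\vartheta^2,\qquad\mu=\varepsilon\vartheta\sqrt{2-\varepsilon^2\vartheta^2}.$$
Then $\nu^2+\mu^2=1$, and

$$x+t\nu(x)=t-L=:x_*\qquad\text{for }|x|\le L/2. \tag{23}$$

Choose smooth unit vectors $\xi_\pm(x)$ on $[-1,1]$ with $U_0\xi_\pm=\pm\xi_\pm$. Define
$$U_0^\sharp=\nu U_0+\mu\big(e^{-2imx/L}\xi_-\xi_+^*+e^{2imx/L}\xi_+\xi_-^*\big),$$
repeating the modification in every period in the periodic case. This is a traceless Hermitian involution, so it defines $u_0^\sharp\in\mathcal X^\infty$. Estimate (21) follows by differentiation for integer $s$, and by interpolation in general.

Fix $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\|\chi\|=1$. Put
$$g_\pm=L^{-1/2}\chi(x/L)\,e^{\pm imx/L}\xi_\pm.$$
Then $U_0^\sharp g_+=\nu g_++\mu g_-$. In the variable $y=x/L$, the functions $g_+$, $\nu g_+$ and $\mu g_-$ are $L^{-1/2}e^{\pm imy}$ times functions that are uniformly bounded in $C_c^\infty(-\frac12,\frac12)$. So their Fourier transforms decay rapidly away from the frequencies $\pm m/L$.

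Let $f=\varphi(LD)g_+$, where $\varphi$ is smooth, vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Then $f\in\mathcal H_+$ is a Schwartz function, and
$$\|(1+|x|)(f-g_+)\|+\|T_0^\sharp f-\nu g_+\|+\|H_0^\sharp f-\mu g_-\|\lesssim m^{-N}.$$
By (23), $\|(x-x_*+tT_0^\sharp)f\|\lesssim(1+t)m^{-N}$. Also $\|f\|\lesssim1$ and $\|\mu g_-\|\ge\varepsilon/2$. Now (20), applied to $u^\sharp$, gives (22). ∎

**Proof of Theorem 3.** Fix $u_0\in\mathcal X^\infty$ and an integer $k$. Apply Lemma 7 with $L=1$ and $t=m^{2k+2}$, so that $\varepsilon=m^{-k-1}$. By (21), $\|u_0^\sharp-u_0\|_{H^k}\lesssim1/m$. Since $N$ in (22) is arbitrary, $\|u^\sharp(t)-\mathbf p\|_{H^{1/2+\gamma}}$ exceeds any fixed power of $t$ for large $m$.

Hence, for each $n\ge2$, the set
$$\big\{u_0\in\mathcal X^\infty:\ \|u(t)-\mathbf p\|_{H^{1/2+1/n}}>t^n\ \text{ for some }t>n\big\}$$
is dense. It is open by Theorem 2(a). The space $\mathcal X^\infty$ is completely metrizable, so by Baire's theorem the intersection of these sets is a dense $G_\delta$. Every datum in it has the stated property. ∎

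**Proof of Theorem 2(b).** Fix $t>0$ and choose $k$ with $k(1-s)>s$. Apply Lemma 7 with $L=m^{-k}$ and let $m\to\infty$. By (21),
$$\|u_0^\sharp-u_0\|_{H^s}\lesssim t^{-1/2}m^{s-k(1-s)}\to0.$$
Here $\varepsilon=t^{-1/2}m^{-k/2}$. So (22) with large $N$ gives $\|u^\sharp(t)-\mathbf p\|_{H^r}\to\infty$ for every $r>\frac12$. This proves the first assertion.

For the second, we use the result of [GL3, TT] that $\Phi_t$ is continuous on $\mathcal X^{1/2}$ and agrees with the classical flow on rational data. Rational maps are dense in $\mathcal X^1$. Indeed, the closure of the image of a map in $\mathcal X^1$ omits a point, and we can approximate its stereographic projection from that point by trigonometric polynomials or rational functions. By Theorem 2(a), $\Phi_t$ therefore agrees with our flow on $\mathcal X^1$.

For rational $t\ne0$ and $n\ge1$, consider
$$\big\{u_0\in\mathcal X^s:\ \|\Phi_t(u_0)-\mathbf p\|_{H^{1/2+1/n}}>n\big\},$$
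where the value $+\infty$ is allowed. This set is open, by the continuity of $\Phi_t$ and Fatou's lemma. It is dense, by the first assertion and the density of $\mathcal X^\infty$ in $\mathcal X^s$. The intersection of these countably many sets is the required dense $G_\delta$. ∎
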